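\documentclass{amsart}
\usepackage{amssymb,amsmath,enumitem,hyperref}

\title{On the breakdown of stochastic stability for a mixing polynomial map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\eps{\varepsilon}
\newcommand\cO{\mathcal{O}}
\newcommand\cM{\mathcal{M}}
\newcommand\cU{\mathcal{U}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cL{\mathcal{L}}

\begin{document}

\begin{abstract}
A dynamical system is \emph{stochastically stable} if small random errors have little effect on its long-term statistics. For smooth interval maps, stability has been proved under a succession of hypotheses on the critical orbits, and is found together with an absolutely continuous invariant measure. We ask whether such a measure, if mixing, is by itself enough.

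It is not. We construct a real polynomial of degree seven whose attractor carries a mixing absolutely continuous invariant probability measure with positive Lyapunov exponent, and for which \emph{every} invariant probability measure is a zero-noise limit. The noise is additive and may be taken uniform on $[-\sigma,\sigma]$. The proof compares three timescales near a Misiurewicz parameter.
\end{abstract}

\maketitle

\section{Introduction}

There are two classical ways to single out an invariant measure of a chaotic system. One can record the statistics of typical orbits. Or one can add noise, wait for equilibrium, and let the noise tend to zero. We show that the two can disagree completely for a mixing polynomial map of the interval. Precise results are in \S\ref{sectStatements}.

Let $f$ be a smooth map of a compact interval $I$ into its interior. A point $x$ is \emph{generic} for an invariant probability measure $\mu$ if
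\[
 \frac1n\sum_{j=0}^{n-1}\varphi(f^j(x))\to\int\varphi\,d\mu
\]
for all continuous $\varphi$. The measure is \emph{physical} if its generic points have positive Lebesgue measure. The standard examples are ergodic absolutely continuous invariant probability measures (\emph{acips}).

\subsection{Stochastic stability.}
Replace the orbits of $f$ by the Markov chain
\begin{equation}\label{eqChain}
 x_j=f(x_{j-1})+\sigma\xi_j,
\end{equation}
where the $\xi_j$ are independent and, say, uniform on $[-1,1]$. Weak accumulation points of its stationary measures as $\sigma\to0$ are called \emph{zero-noise limits}. A map with a unique physical measure $\mu$ is \emph{stochastically stable} if $\mu$ is its only zero-noise limit. The idea of selecting measures in this way goes back to Kolmogorov, see \cite{ER}.

Uniformly hyperbolic attractors are stochastically stable \cite{Kif,You}. For interval maps with critical points, stability was proved by Katok and Kifer \cite{KK}, Benedicks and Young \cite{BY}, Tsujii \cite{Tsu} and Baladi and Viana \cite{BV}, under various conditions on the growth and recurrence of critical orbits. By Avila and Moreira \cite{AM}, almost every non-hyperbolic quadratic map is covered.

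The weakest growth condition we know of is due to Shen \cite{Shen}. He allows any finite number of non-flat critical points $c$ and requires that $\sum_n|Df^n(f(c))|^{-1}<\infty$ for each. Recent work of Ji \cite{Ji} treats weakly hyperbolic contracting Lorenz maps. There are also general criteria \cite{AA,AV}, which assume expansion along the \emph{random} orbits.

\subsection{The breakdown of stochastic stability.}
These results support the common expectation that a well-behaved physical measure survives small noise; see \cite{Via,BDV} for the general picture. Its most basic test is the following question.
\begin{quote}\emph{If a smooth interval map has a mixing acip, supported on a whole attractor, must it be stochastically stable?}\end{quote}
Stability can fail for piecewise smooth maps with a periodic turning point \cite{Kel,BK}. It can also fail trivially, when noise lets orbits leave the support of $\mu$ for good. Neither mechanism is available here, and to our knowledge the question has remained open.

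We answer it in the negative (Theorem~\ref{thmMain}). The example is a polynomial with two critical points and negative Schwarzian derivative, and the noise may be taken uniform and centred. Its zero-noise limits include all its invariant measures, for instance the Dirac mass at a repelling fixed point.

\subsection{Three timescales.}
Our starting point is an idea of Dobbs and Korepanov \cite{DK}, who study deterministic perturbations of a Misiurewicz map. A parameter change of size $r$ can return the critical point to itself in about $\log(1/r)$ steps, creating a sink whose immediate basin has size about $r$. They show that the perturbed map behaves well outside a region of this size. Orbits therefore need a time of order $r^{-1}$ to notice the sink. Whether the perturbation is seen depends on how this capture time compares with the time of observation.

We use such a comparison to control infinite-time averages. First we open the sink slightly, turning it into a \emph{trap} which orbits leave after about $r^{-3/4}$ turns. Deterministic orbits still need time $r^{-1}$ to find the trap, so they spend a vanishing proportion of their time in it.

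Next we aim a second critical point, of order six, so that its fold lands just outside the trap and points away from it. Without noise this has little effect. Noise of size $r^4$ is too weak to disturb the trap, yet strong enough to push the tip of the fold inside. Up to a logarithm, the tip is visited once in $r^{-2/3}$ steps. Since
\[
 r^{-2/3}\ \ll\ r^{-3/4}\ \ll\ r^{-1},
\]
noisy orbits are nearly always in the trap. A Baire argument repeats the construction at infinitely many scales.

\subsection{Related constructions.}
Almost invariant cycles of intervals were used by Johnson \cite{Joh} and by Hofbauer and Keller \cite{HK} to produce quadratic maps without an acip or without a physical measure. Perturbations which make the critical orbit follow a prescribed cycle appear in work on statistical instability \cite{Thu,DT}. Saddle-node bottlenecks in unimodal families are studied in \cite{HY}. Identifying a limit measure through its entropy is also a known device \cite{Tsu,DT}. What is new here is a trap that is negligible for the map and dominant for its random perturbation.

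\subsection{Organisation.}
Section~\ref{sectStatements} contains the definitions and theorems. In \S\ref{sectPrel} we collect facts about postcritically finite maps, and in \S\ref{sectTrap} we construct the trap. We show in \S\ref{sectBreak} that it captures the noisy orbits, and in \S\ref{sectPersist} that it hardly changes the acip. The limit map is obtained in \S\ref{sectLimit}.

\section{Statements}\label{sectStatements}

For $a=(u,v)$ with $u>1$ and $v<0$, put
\[
 f_a(x)=u+42(v-u)\int_0^x y(1-y)^5\,dy .
\]
Then $Df_a(x)=42(u-v)x(x-1)^5$. The critical points are $0$ and $1$, of orders two and six, with $f_a(0)=u$ and $f_a(1)=v$. The \emph{core} is $\Lambda_a=[v,u]$, and the \emph{postcritical set} is
\[
 P_a=\{f_a^j(0),\,f_a^j(1): j\ge1\}.
\]
In \S\ref{sectPrel} we fix an open set $\cO$ of parameters and a compact interval $I$. For $a\in\cO$ we have $f_a(I)=\Lambda_a$, and $\Lambda_a$ lies in $I$ at a definite distance from $\partial I$. Hence for small $\sigma$ the chain \eqref{eqChain} stays in $I$, where it has at least one stationary probability measure. We call such a measure \emph{$\sigma$-stationary}.

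\begin{dfn}
An \emph{$L$-noise} is a sequence of independent identically distributed random variables $\xi_j\in[-1,1]$ whose density on $[-1,1]$ takes values in $[L^{-1},L]$. A noise is \emph{admissible} if it is an $L$-noise for some $L$.
\end{dfn}

\begin{dfn}
The map $f_a$ is \emph{topologically exact} if every non-degenerate interval in $\Lambda_a$ has an iterate equal to $\Lambda_a$.
\end{dfn}

\begin{thm}[A mixing acip without stochastic stability]\label{thmMain}
There is $a\in\cO$ for which $f=f_a$ has the following properties.
\begin{enumerate}[label=(\alph*)]
\item The map $f$ is topologically exact and has an acip $\mu$ with support $\Lambda_a$. For every absolutely continuous probability measure $m'$ on $I$, $f^j_*m'\to\mu$ in total variation. Lebesgue almost every point of $I$ is generic for $\mu$ and has positive Lyapunov exponent.
\item For every $f$-invariant probability measure $\nu$ on $I$ there is a sequence $\sigma_j\to0$ such that, for every admissible noise, any choice of $\sigma_j$-stationary measures converges weakly to $\nu$.
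\end{enumerate}
\end{thm}

The theorem is deduced from a perturbation result for Misiurewicz maps of a special kind.

\begin{dfn}
Let $\cM$ be the set of $a\in\cO$ such that $f_a$ is topologically exact, $P_a$ contains no critical point, and both critical orbits fall onto one periodic orbit. We write $\nu_a$ for the invariant probability measure on that orbit.
\end{dfn}

For $a\in\cM$ there is a unique acip $\mu_a$, whose density we denote by $\rho_a$.

\begin{thm}[Perturbation]\label{thmPert}
For each $b\in\cM$ there are $a_n\in\cM$ with $a_n\to b$, and numbers $\sigma_n\to0$, such that:
\begin{enumerate}[label=(\alph*)]
\item \emph{(Breakdown under noise.)} For each $L$, the $\sigma_n$-stationary measures of $f_{a_n}$ converge weakly to $\nu_b$, uniformly over all $L$-noises and all choices of stationary measure.
\item \emph{(Persistence without noise.)} $\|\rho_{a_n}-\rho_b\|_{L^1}\to0$.
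\end{enumerate}
\end{thm}

\begin{rem}
In Theorem~\ref{thmMain}, $\log|Df|$ is $\mu$-integrable, so typical orbits approach the critical points slowly. Thus $f$ is non-uniformly expanding in the usual sense. The hypothesis on random orbits in \cite{AA,AV} cannot be replaced by its deterministic counterpart, and the summability condition in \cite{Shen} cannot be replaced by the existence of a mixing acip.
\end{rem}

\begin{rem}
Our construction needs two critical points. We do not know whether there is a unimodal example for centred noise, and we make no claim about typical parameters.
\end{rem}

\section{Preliminaries}\label{sectPrel}

We write $X\lesssim Y$ if $X\le CY$ for a constant $C$, and $X\simeq Y$ if also $Y\lesssim X$. Constants may depend on the base parameter $b$ and on $L$, but not on $n$. Lebesgue measure is denoted by $|\cdot|$.

All critical points of $f_a$ are real, so $f_a$ has negative Schwarzian derivative. The same is true of any composition of maps $f_a+\sigma\xi_j$. We call these \emph{noisy compositions}, and we allow $\sigma=0$.

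\begin{lem}[Koebe principle, {\cite[Chapter~IV]{dMvS}}]\label{lemKoebe}
Let $\varphi$ be a diffeomorphic inverse branch of a noisy composition, defined on an interval $\hat E$. Let $E$ be the concentric interval of half the length. On $E$ we have $|D\varphi|\simeq|\varphi(E)|/|E|$, and $\log|D\varphi|$ is Lipschitz with constant $\lesssim|E|^{-1}$. The constants are universal.
\end{lem}

\begin{lem}[{\cite{Mis,Led,dMvS}}]\label{lemMis}
Suppose that $f_a(\Lambda_a)=\Lambda_a$ and that $P_a$ is finite and contains no critical point. Then all cycles are repelling, and every non-degenerate interval in $\Lambda_a$ has an iterate with a critical point in its interior.

If $f_a$ is also topologically exact, it has a unique acip $\mu_a$. Its support is $\Lambda_a$, and $h(\mu_a)=\int\log|Df_a|\,d\mu_a$. The iterates of every absolutely continuous probability measure on $\Lambda_a$ converge to $\mu_a$ in total variation.
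\end{lem}

\begin{lem}\label{lemBase}
There are a parameter $a_*=(u,v)$ and points $v<q_-<0<q<1<q_+<u$ such that $f=f_{a_*}$ satisfies
\[
 f(v)=q_-,\qquad f(u)=q_+,\qquad f(q_-)=f(q_+)=f(q)=q.
\]
This map is topologically exact.
\end{lem}

\begin{proof}
For $u\ge1$ and $v\le0$, let $\varphi_-,\varphi_0,\varphi_+$ be the inverse branches of $f_{(u,v)}$ on $[v,u]$ with values in $(-\infty,0]$, $[0,1]$ and $[1,\infty)$. Their ranges lie in a compact interval $K$ independent of $(u,v)$, and $\varphi_\pm$ are increasing. So
\[
 (v,q_-,q,q_+,u)\mapsto
 \bigl(\varphi_-(q_-),\varphi_-(q),\varphi_0(q),\varphi_+(q),\varphi_+(q_+)\bigr)
\]
is a continuous self-map of the compact convex set of tuples in $K$ with $v\le q_-\le0\le q\le1\le q_+\le u$. A fixed point gives the stated relations. Since $f(0)\ge1$ and $f(1)\le0$, they force $0<q<1$, then $q_-<0$ and $q_+>1$, and then $v<q_-$ and $q_+<u$.

By Lemma~\ref{lemMis}, any non-degenerate interval in the core has an iterate containing $q$, and a later one containing both $q$ and a critical point. The next iterate contains $[v,q]$ or $[q,u]$. The image of either contains $[0,1]$, which is mapped onto the core.
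\end{proof}

Let $I$ be a slightly enlarged copy of $\Lambda_{a_*}$, and let $I'\subset\operatorname{int}\Lambda_{a_*}$ be a compact interval with $[0,1]$ in its interior. Choose a small open neighbourhood $\cO$ of $a_*$. Then for $a\in\cO$ we have $f_a(I)=\Lambda_a$ and $I'\subset\Lambda_a\subset I$, with definite margins. Note that $a_*\in\cM$.

The map $f_a$ is concave on $(-\infty,0]$ and convex on $[1,\infty)$. Hence its bounded real orbits fill a completely invariant interval, whose interior points all enter $\Lambda_a$. Let $m$ be normalized Lebesgue measure on this interval. For $a\in\cM$ we have $f^j_{a*}m\to\mu_a$. If $\hat E\subset I$ misses $P_a$, all inverse branches of $f_a^j$ are defined on $\hat E$. Summing Lemma~\ref{lemKoebe} over them and letting $j\to\infty$ gives
\begin{equation}\label{eqDensity}
 \rho_a\lesssim|E|^{-1}\quad\text{and}\quad
 \operatorname{Lip}\rho_a\lesssim|E|^{-2}\quad\text{on }E,
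\end{equation}
uniformly in $a\in\cM$.

\begin{lem}\label{lemCover}
Let $b\in\cM$ and $\eta>0$. There is $M$ such that the following holds for $a$ near $b$ and $\sigma$ small. If $F$ is a noisy composition of at least $M$ maps and $J\subset I$ is an interval with $|J|\ge\eta$, then $F(J)\supset I'$.
\end{lem}

\begin{proof}
By exactness and compactness, there is $M$ with $f_b^M(J)=\Lambda_b$ for all such $J$. Continuity gives the claim for compositions of length $M$. It persists afterwards, because $f_a(I')+\sigma\xi\supset I'$.
\end{proof}

The next lemma is our tool for proving convergence of densities.

\begin{lem}\label{lemCont}
Let $a_n\to b\in\cM$. Suppose that both critical orbits of $f_{a_n}$ fall onto the continuation of one fixed cycle of $f_b$. Suppose also that the sets $P_{a_n}$ contain no critical point and accumulate only on a countable compact set $P_\infty$. Then $a_n\in\cM$ for large $n$. If moreover
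\begin{equation}\label{eqUI}
 \lim_{\eps\to0}\limsup_{n\to\infty}
 \int_{|x-i|<\eps}\bigl|\log|x-i|\bigr|\,d\mu_{a_n}=0
 \qquad (i=0,1),
\end{equation}
then $\rho_{a_n}\to\rho_b$ in $L^1$. Condition \eqref{eqUI} holds automatically for $i\notin P_\infty$.
\end{lem}

\begin{proof}
Write $f_n=f_{a_n}$ and $\mu_n=\mu_{a_n}$. By Lemma~\ref{lemMis}, every non-degenerate interval in the core of $f_n$ has an iterate meeting the cycle. The cycle is uniformly repelling, so a later iterate has length bounded below independently of $n$. Lemma~\ref{lemCover} now gives exactness. The last sentence of the statement follows from \eqref{eqDensity}.

Pass to a subsequence along which $\mu_n\to\mu_*$ weakly. Then $\mu_*$ is $f_b$-invariant. By \eqref{eqDensity} it is absolutely continuous off the countable set $P_\infty$. Its atomic part is invariant, hence carried by cycles. Thus
\[
 \mu_*=\alpha\mu_b+(1-\alpha)\nu,
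\]
where $\nu$ has zero entropy and positive Lyapunov exponent.

Let $\cQ$ be the partition of $I$ by the points $0$ and $1$. By Lemma~\ref{lemMis} it generates for $(f_n,\mu_n)$, so
\[
 h(\mu_n)\le\frac1jH_{\mu_n}\Bigl(\bigvee_{l<j}f_n^{-l}\cQ\Bigr)
 \qquad\text{for each } j.
\]
The measure $\mu_*$ has no atoms at precritical points. We may therefore let $n\to\infty$ and then $j\to\infty$, which gives $\limsup h(\mu_n)\le h(\mu_*)$. On the other hand, \eqref{eqUI} gives
\[
 h(\mu_n)=\int\log|Df_n|\,d\mu_n\to\int\log|Df_b|\,d\mu_* .
\]
Therefore
\[
 \alpha h(\mu_b)\ge\alpha h(\mu_b)+(1-\alpha)\int\log|Df_b|\,d\nu ,
\]
and $\alpha=1$. So $\mu_n\to\mu_b$ weakly. By \eqref{eqDensity} the densities converge pointwise off $P_\infty$, and hence in $L^1$.
\end{proof}

Fix $b\in\cM$. Choose a periodic point $q$ of $f_b$, of period $s$, and integers $k_i\ge1$ with $f_b^{k_i}(i)=q$ for $i=0,1$. Let $q_a$ be the continuation of $q$ and $\lambda=\lambda_a$ its multiplier. The Poincar\'e function $\Psi=\Psi_a\colon\R\to\R$ is analytic in $(a,z)$ and is determined by
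\[
 f_a^s(\Psi(z))=\Psi(\lambda z),\qquad \Psi(0)=q_a,\qquad D\Psi(0)=1 .
\]
The critical values of $\Psi_b$ lie in $P_b$, and $\Psi_b(\R)=\Lambda_b$ by exactness. For $x$ near $i$ we write
\begin{equation}\label{eqChart}
 f_a^{k_i}(x)=\Psi(\tau_i+\alpha_i(x)),
\end{equation}
where $\tau_i=\tau_i(a)$ vanishes at $b$, and
\[
 \alpha_0(x)=A_0x^2(1+O(x)),\qquad \alpha_1(x)=A_1(x-1)^6(1+O(x-1)).
\]
The coefficients $A_i$ are non-zero, since $P_b$ contains no critical point.

Up to affine conjugacy, $\{f_a\}$ is the family of polynomials with two critical points of multiplicities one and five. Transversality at postcritically finite polynomials therefore takes the following form.

\begin{lem}[Transversality, {\cite{Lev,LSS}}]\label{lemTrans}
The map $a\mapsto(\tau_0,\tau_1)$ is a local diffeomorphism at $b$.
\end{lem}

We use $(\tau_0,\tau_1)$ as coordinates near $b$ and put $Q_n=\{|\tau_0|,|\tau_1|\le n^{-2}\}$. Then $\lambda_a^n/\lambda_b^n\to1$ uniformly on $Q_n$.

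If $\Psi_b(z)$ is periodic or preperiodic, let $\Gamma(z)$ be the closure of
\[
 \{f_b^l(\Psi_b(\lambda_b^{-j}z)): j,l\ge0\}.
\]
This set is countable, compact and forward invariant. It accumulates only on the cycle of $q$.

\begin{lem}\label{lemRetarget}
Given any cycle of $f_b$ in $\Lambda_b$, there are $a_n\in\cM$ with $a_n\to b$ and $\rho_{a_n}\to\rho_b$ in $L^1$ whose critical orbits fall onto the continuation of that cycle.
\end{lem}

\begin{proof}
We may assume that it is not the cycle of $q$. Take a point $q'$ on it and $\zeta$ with $\Psi_b(\zeta)=q'$. Since $q'\notin P_b$, we can continue $\zeta$ so that $\Psi_a(\zeta_a)=q'_a$. For large $n$, Brouwer's theorem gives $a_n\in Q_n$ with $\tau_0=\tau_1=\lambda_a^{-n}\zeta_a$.

Both critical orbits then land on $q'_{a_n}$. The postcritical sets accumulate on $P_b\cup\Gamma(\zeta)$, which contains no critical point. Apply Lemma~\ref{lemCont}.
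\end{proof}

\section{The trap}\label{sectTrap}

We keep $b\in\cM$ fixed. Let $n$ be a large even integer and let $a\in Q_n$.

The zeros of $\Psi_b$ are simple, because $0\notin P_b$. There are at least two, because $0$ has several preimages in $\Lambda_b$ under a high power of $f_b^s$. At adjacent zeros $D\Psi_b$ has opposite signs. So we can choose zeros $\zeta_0,\zeta_1$ with $A_i\,D\Psi_b(\zeta_i)>0$. Continue them to zeros of $\Psi_a$, and set
\[
 \Phi_i(w)=\Psi(\zeta_i+w),\qquad
 r=\bigl(\lambda^nA_0\,D\Phi_0(0)\bigr)^{-1}\simeq|\lambda_b|^{-n}.
\]
Each $\Phi_i$ is a local diffeomorphism fixing $0$. For $0\le t_0\le r$ and $0\le t_1\le1000r$, define
\[
 g_0(x)=\Phi_0\bigl(\Phi_0^{-1}(t_0)+\lambda^n\alpha_0(x)\bigr),\qquad
 g_1(x)=\Phi_1\bigl(\Phi_1^{-1}(t_1)+\lambda^{3n}\alpha_1(x)\bigr).
\]
We consider $g_i$ on $D_i=\{|x-i|\le2\sqrt{\kappa r}\}$, where $\kappa>0$ is a small constant. There $g_i$ decreases to the left of $i$ and increases to the right, and
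\begin{equation}\label{eqShape}
 \frac12\le\frac{g_0(x)}{t_0+x^2/r}\le2,\qquad
 g_1(x)\simeq t_1+\frac{(x-1)^6}{r^3}.
\end{equation}
The rescaled map $G(X)=g_0(rX)/r$ satisfies
\begin{equation}\label{eqLimit}
 G(X)-(t_0/r+X^2)\to0\quad\text{in $C^2$ on bounded sets, as }n\to\infty.
\end{equation}
By \eqref{eqShape}, $G(X)\ge X^2/2$. Hence points with $|x|\ge4r$ leave $D_0$ after $O(\log n)$ iterates of $g_0$.

Put $p_0=k_0+sn$ and $p_1=k_1+3sn$. By \eqref{eqChart}, $g_i=f_a^{p_i}$ on $D_i$ provided that
\begin{equation}\label{eqFix}
 \tau_0=\lambda^{-n}\bigl(\zeta_0+\Phi_0^{-1}(t_0)\bigr),\qquad
 \tau_1=\lambda^{-3n}\bigl(\zeta_1+\Phi_1^{-1}(t_1)\bigr).
\end{equation}

Periodic points of $f_b$ are dense in the core. Choose one, $x_*\in(0,\kappa)$, outside the cycle of $q$, and keep the name $x_*$ for its continuation. Let
\[
 N=\lfloor|\lambda_b|^{3n/4}\rfloor\simeq r^{-3/4}.
\]

\begin{lem}\label{lemParam}
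For all large even $n$ there are $a_n\in Q_n$ and $t_0,t_1$ satisfying \eqref{eqFix} such that
\[
 0<g_0(0)<\dots<g_0^N(0)=x_*,\qquad
 t_1=g_0^{N-j}(0)\in[4r,1000r]
\]
for some $j=O(\log n)$.
\end{lem}

\begin{proof}
First let $a\in Q_n$ be arbitrary. Extend $g_0$ to the right of $D_0$ with slope one; there it is at least $2\kappa>x_*$. The value $g_0^N(0)$ is continuous in $(a,t_0)$ and strictly increasing in $t_0$. It vanishes for $t_0=0$. For $t_0=r$ it exceeds $x_*$, by \eqref{eqLimit} and \eqref{eqShape}. So there is a unique $t_0(a)$ with $g_0^N(0)=x_*$, and it depends continuously on $a$. The orbit of $0$ is increasing and lies in $D_0$ before time $N$.

Choose $j$ so that $(x_*/r)^{2^{-j}}\in[20,400)$ at $a=b$, and put $t_1(a)=g_0^{N-j}(0)$. For $X\ge1$ we have $X^2/2\le G(X)\le4X^2$, while $G\le4$ on $[0,1]$. Pulling $x_*$ back $j$ times gives
\[
 \tfrac14(4x_*/r)^{2^{-j}}\le t_1/r\le2(x_*/r)^{2^{-j}} .
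\]
So $t_1(a)\in[4r,1000r]$ throughout $Q_n$.

With these choices, the right-hand sides of \eqref{eqFix} are continuous on $Q_n$ and exponentially small in $n$. Brouwer's theorem gives a solution $a_n\in Q_n$.
\end{proof}

From now until the end of \S\ref{sectPersist} we write $f=f_{a_n}$. Let $\zeta_*=\zeta_0+\Phi_0^{-1}(x_*)$, evaluated at $b$, and set
\[
 P_*=P_b\cup\Gamma(\zeta_0)\cup\Gamma(\zeta_1),\qquad
 P_\infty=P_*\cup\Gamma(\zeta_*).
\]

\begin{lem}\label{lemPost}
The point $1$ is not in $P_\infty$, and $0$ is isolated in $P_\infty$. The sets $P_{a_n}$ accumulate only on $P_\infty$, and $a_n\in\cM$ for large $n$.

If $\delta$ is small and $n$ is large, the orbit of $0$ visits $(-2\delta,2\delta)$ only at the times $lp_0$ with $0\le l<N$. The orbit of $1$ visits it only at the times $p_1+lp_0$ with $0\le l<j$.
\end{lem}

\begin{proof}
Under $f_b$, each point of $P_\infty\setminus P_b$ eventually hits $0$ or $x_*$, and the point $1$ does neither. Also $1\notin P_b$. The set $P_\infty$ accumulates only on the cycle of $q$, so $0$ is isolated in it.

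By \eqref{eqShape}, $g_0^l(0)=O(\sqrt r)$ for $l<N$. So each of the first $N-1$ turns of the critical orbit follows $P_b$, lingers near the cycle of $q$, and returns along $\Gamma(\zeta_0)$. It comes near $0$ only at its end, since $0$ is not periodic for $f_b$. The last turn returns along $\Gamma(\zeta_*)$, which misses $0$, and ends on the cycle of $x_*$.

The orbit of $1$ follows $P_b$ and $\Gamma(\zeta_1)$ until time $p_1$, when it joins the orbit of $0$. In particular $P_{a_n}$ contains no critical point, and Lemma~\ref{lemCont} gives $a_n\in\cM$.
\end{proof}

The next lemma says that the trap is slow, even in the presence of small errors.

\begin{lem}\label{lemSlow}
We have $t_0/r\to1/4$. If $|X_0|\le1/4$ and $X_{l+1}=G(X_l)+O(r^2)$, then $|X_l|\le1$ for all $l\le cN$, where $c>0$ is a constant.
\end{lem}

\begin{proof}
Let $\eta$ be the minimum of $G(X)-X$ on $[0,4]$, attained at $X_*$. It is positive, since the orbit of $0$ crosses this interval. By \eqref{eqLimit}, $X_*\to1/2$, $\eta=t_0/r-1/4+o(1)$, and
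\[
 \eta+\tfrac12(X-X_*)^2\le G(X)-X\le\eta+\tfrac32(X-X_*)^2
 \quad\text{on }[0,4].
\]
By the lower bound, the crossing takes $O(\eta^{-1/2})$ steps. By Lemma~\ref{lemParam} it takes $N-O(\log n)$ steps. So $\eta\lesssim N^{-2}$, and $t_0/r\to1/4$.

Since $r^2\ll N^{-2}$, we can choose $\eta'\simeq N^{-2}$ which exceeds $\eta$ plus the size of the errors. We have $0<X_1<X_*$, and the later $X_l$ are positive. As $G$ is increasing on $[0,4]$, the upper bound gives, by induction,
\[
 X_l\le X_*+3l\eta'\qquad\text{as long as }3l\eta'\le\sqrt{\eta'} .
\]
The result follows.
\end{proof}

\section{Breakdown of stochastic stability}\label{sectBreak}

In this section we prove Theorem~\ref{thmPert}(a). Put $\sigma=\sigma_n=Sr^4$, where $S$ is a large constant depending only on $b$, chosen below. For each $n$, take any $L$-noise and any $\sigma$-stationary measure $\pi_n$. Let $V$ be the interval around $1$ on which $|f(x)-f(1)|\le\sigma/2$. Then
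\[
 |V|\simeq r^{2/3}.
\]
Our strategy is to estimate $\pi_n(V)$ in two ways. Visits to $V$ lead into the trap, so they must be rare. But if $\pi_n$ has definite mass away from $P_*$, they are frequent.

\begin{lem}\label{lemTurn}
Let $(x_l)$ be a noisy orbit, and fix $R$.
\begin{enumerate}[label=(\alph*)]
\item If $|x_0|\le Rr$, then $x_{p_0}=g_0(x_0)+O(r^3)$.
\item If $x_0\in V$, then $x_{p_1}=O(r)$. Moreover $|x_{p_1}|\le r/4$ with probability $\gtrsim1$.
\end{enumerate}
In both cases the orbit stays within $o(1)$ of $P_*$ from time $1$ to the time indicated, whatever the values of the noise.
\end{lem}

\begin{proof}
Apart from a bounded number of steps at each end, the noiseless orbit lies near the cycle of $q$, in a region where $\Psi^{-1}$ is a chart. In this chart, a block of $s$ noisy steps acts as $z\mapsto\lambda z+O(\sigma\max|\xi_l|)$. The steps at the two ends are Lipschitz. So the noise variables $\xi_l$ with $l\ge l_0$ displace the point at time $p_i$ by
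\begin{equation}\label{eqError}
 O\Bigl(\sigma\sum_{l=l_0}^{p_i}|\xi_l|\,|\lambda|^{(p_i-l)/s}\Bigr).
\end{equation}
This is $O(r^3)$ for $i=0$ and $O(r)$ for $i=1$. The displacements at earlier times obey the same bounds, so by induction the orbit does remain in the chart. This proves everything except the probability estimate.

On the $2\sigma$-neighbourhood of $f(1)$, the map $f^{p_1-1}$ has derivative $\simeq r^{-3}$ in absolute value, with constants independent of $S$. It sends $f(1)$ to $t_1\le1000r$. Take $S$ large. Then there is an interval $J_*$ of length $\simeq\sigma$, within $\sigma/2$ of $f(1)$, which $f^{p_1-1}$ maps into $[-r/8,r/8]$. For $x_0\in V$, the point $x_1$ lies in $J_*$ with probability $\gtrsim1$.

For $i=1$ and $l_0=2$, the bound \eqref{eqError} is $O(r\sum_{l\ge2}|\xi_l||\lambda|^{-l/s})$. This is at most $r/8$ if a fixed number of the variables $\xi_2,\xi_3,\dots$ are small enough. That event has probability $\gtrsim1$ and is independent of $\xi_1$.
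\end{proof}

\begin{lem}\label{lemUpper}
$\pi_n(V)\lesssim r^{3/4}$.
\end{lem}

\begin{proof}
Start at any point of $V$. With probability $\gtrsim1$ we have $|x_{p_1}|\le r/4$. By Lemmas~\ref{lemTurn}(a) and~\ref{lemSlow}, the orbit then stays near $P_*$ for at least $cN$ steps. Since $1\notin P_*$, it does not visit $V$ during that time. So the expected return time to $V$ is $\gtrsim N$ from every point of $V$. Kac's inequality gives $\pi_n(V)\lesssim N^{-1}$.
\end{proof}

\begin{lem}\label{lemLower}
Each $z\in\Lambda_b\setminus P_*$ has a neighbourhood $E$ with the following property. If $\pi_n(E)\ge c_0>0$ along a subsequence, then $\pi_n(V)\gtrsim r^{2/3}/n$ along it.
\end{lem}

\begin{proof}
Let $E\subset\hat E\subset\tilde E\subset I$ be the intervals centred at $z$ with radii $\delta$, $2\delta$ and $4\delta$. Take $\delta$ so small that $|\tilde E|<1$ and the closure of $\tilde E$ misses $P_*$.

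\emph{Inverse branches.} Fix $C$. In $Cn$ steps there is time for only a bounded number of turns, and by Lemma~\ref{lemTurn} each turn takes points of size $O(r)$ to points of size $O(r)$. So every noisy orbit of $0$ or $1$ stays within $o(1)$ of $P_*$ from time $1$ to time $Cn$. Hence, for large $n$, noisy compositions of length at most $Cn$ have no critical values in $\tilde E$. All their inverse branches are defined on $\tilde E$.

\emph{Contraction.} Consider the two-sided stationary process $(x_l,\xi_l)$. Suppose that $x_l,x_{l'}\in E$ with $M\le l'-l\le Cn$. Let $\varphi$ be the inverse branch on $\tilde E$ taking $x_{l'}$ to $x_l$.

The interval $\varphi(\tilde E)$ is mapped onto $\tilde E$, which does not contain $I'$. By Lemma~\ref{lemCover}, it is as short as we please if the constant $M$ is large. By Lemma~\ref{lemKoebe} we can fix $M$ so that $|D\varphi|\le1/4$ on $\hat E$. Then also $\varphi(\hat E)\subset\hat E$.

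Choose $k\simeq n$ with $4^{-k}\le\sigma^2$. Let $T$ be the time elapsed at time $0$ since the $(kM)$th previous visit to $E$. Kac's inequality gives $\mathbb E[T;\,x_0\in E]\le kM$. So with probability at least $c_0/2$ we have
\[
 x_0\in E\quad\text{and}\quad T\le2kM/c_0=O(n).
\]
On this event, composing $k$ of the contractions above shows that the pullback of $\hat E$ to time $-T$ has length at most $\sigma^2$.

By the pigeonhole principle there is a non-random $l=O(n)$ with the following property. With probability $\gtrsim1/n$, the point $x_0$ lies in $\hat E$ and the pullback of $\hat E$ containing $x_{-l}$ has length at most $\sigma^2$.

\emph{Smoothing.} Condition on $x_{-l-1}$ and on $\xi_{-l+1},\dots,\xi_0$. This fixes the family of pullbacks of $\hat E$ to time $-l$ which have length at most $\sigma^2$. The point $x_{-l}$ has density $\simeq\sigma^{-1}$ on an interval $J$ of length $2\sigma$.

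The members of the family which meet $\partial J$ have total probability $O(\sigma)$. If a member $W$ lies inside $J$, then by Lemma~\ref{lemKoebe} the law of $x_0$, given also that $x_{-l}\in W$, has density $\simeq1$ on $\hat E$. Averaging, we obtain
\[
 \pi_n(A)\gtrsim|A|/n\qquad\text{for all Borel }A\subset\hat E .
\]

\emph{Transport to $V$.} By Lemma~\ref{lemCover}, every noisy composition $F$ of a suitable fixed length satisfies $F(\hat E)\supset I'\supset V$. Such maps are uniformly Lipschitz, so $|\hat E\cap F^{-1}(V)|\gtrsim|V|$. By stationarity,
\[
 \pi_n(V)=\mathbb E\,\pi_n(F^{-1}(V))\gtrsim|V|/n .\qedhere
\]
\end{proof}

Since $r$ is exponentially small in $n$, we have $r^{2/3}/n\gg r^{3/4}$. Lemmas~\ref{lemUpper} and~\ref{lemLower} therefore force $\pi_n(E)\to0$ for each of these neighbourhoods $E$.

Any weak limit of the $\pi_n$ is $f_b$-invariant, so it is carried by $\Lambda_b$, and hence by $P_*$. Every point of $P_*$ falls onto the cycle of $q$. Thus the limit is $\nu_b$. The $L$-noises and stationary measures were chosen arbitrarily for each $n$, so the convergence is uniform. This proves Theorem~\ref{thmPert}(a).

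\section{Persistence of the invariant density}\label{sectPersist}

We now prove Theorem~\ref{thmPert}(b). Write $\mu=\mu_{a_n}$. By Lemmas~\ref{lemCont} and~\ref{lemPost}, it is enough to verify \eqref{eqUI} for $i=0$. In the spirit of \cite{DK}, we separate two small central branches from all the others, which have bounded distortion.

Take $\delta$ as in Lemma~\ref{lemPost}, and put $U=(-\delta,\delta)$ and $\hat U=(-2\delta,2\delta)$. Let $Z_i$ be the component of $f^{-p_i}(\hat U)$ containing $i$. For small $\delta$, \eqref{eqShape} gives $Z_i\subset D_i$, so $|Z_i|\lesssim\sqrt r$. Since $1\notin P_\infty$, \eqref{eqDensity} gives
\begin{equation}\label{eqZ1}
 \mu(Z_1)\lesssim\sqrt r .
\end{equation}

\begin{lem}\label{lemSplit}
There is a constant $C$ such that, for all Borel $A\subset U$,
\[
 \mu(A)\le C|A|+\mu(Z_0\cap g_0^{-1}A)+\mu(Z_1\cap g_1^{-1}A).
\]
\end{lem}

\begin{proof}
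Let $l>p_1$, and consider the components $W$ of $f^{-l}(\hat U)$. By Lemma~\ref{lemKoebe}, those which are mapped diffeomorphically onto $\hat U$ contribute at most $C|A|$ in total to $m(f^{-l}A)$.

For any other component, some $f^{l'}(W)$ with $l'<l$ contains a critical point. The orbit of that point lies in $\hat U$ after $l-l'$ steps. By Lemma~\ref{lemPost}, either it was in $Z_0$ exactly $p_0$ steps earlier, or it was at $1$ exactly $p_1$ steps earlier. By connectedness, $f^{l-p_i}(W)\subset Z_i$ for $i=0$ or $i=1$. Hence
\[
 m(f^{-l}A)\le C|A|+\sum_{i=0,1}m\bigl(f^{-(l-p_i)}(Z_i\cap g_i^{-1}A)\bigr).
\]
Let $l\to\infty$.
\end{proof}

\begin{lem}\label{lemZ0}
$\mu(Z_0)\lesssim r^{1/4}$.
\end{lem}

\begin{proof}
Put $Y_0=Z_0$ and $Y_{l+1}=Z_0\cap g_0^{-1}Y_l$. By monotonicity, no point stays in $Z_0$ longer than the critical point does, so $Y_N=\emptyset$. Applying Lemma~\ref{lemSplit} to $Y_0,\dots,Y_{N-1}$ in turn,
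\[
 \mu(Z_0)\le\sum_{l<N}\Bigl(C|Y_l|+\mu(Z_1\cap g_1^{-1}Y_l)\Bigr).
\]
By \eqref{eqZ1}, each term is $O(\sqrt r)$.

For $l\ge n$ we can do better. Points with $|x|\ge4r$ leave $Z_0$ in $O(\log n)$ turns, so $Y_l\subset(-4r,4r)$. The fold of $g_1$ points away from the trap: $g_1\ge t_1\ge4r$ on $Z_1$. Thus $Z_1\cap g_1^{-1}Y_l$ is empty and the term is $O(r)$. Altogether,
\[
 \mu(Z_0)\lesssim n\sqrt r+Nr\lesssim r^{1/4}.\qedhere
\]
\end{proof}

By Lemma~\ref{lemSlow}, $g_0\ge t_0\ge r/8$ on $Z_0$. Also $g_1\ge4r$ on $Z_1$. So Lemma~\ref{lemSplit} gives, for $\eps<\delta$,
\begin{align*}
 \int_{|x|<\eps}\bigl|\log|x|\bigr|\,d\mu
 &\lesssim\eps|\log\eps|+\bigl(\mu(Z_0)+\mu(Z_1)\bigr)|\log r|\\
 &\lesssim\eps|\log\eps|+r^{1/4}|\log r| .
\end{align*}
This proves \eqref{eqUI}, and with it Theorem~\ref{thmPert}.

\section{Passage to the limit}\label{sectLimit}

It remains to prove Theorem~\ref{thmMain}. Let $\mathcal X$ be the closure of
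\[
 \{(a,\rho_a):a\in\cM\}
\]
in $\cO\times L^1(I)$. It is non-empty and completely metrizable. For every $(a,\rho)\in\mathcal X$, the measure $\rho\,dx$ is an acip for $f_a$, since invariance passes to the limit. We show that a residual subset of $\mathcal X$ has the required properties.

\subsection{Deterministic properties.}
Let $\cL_a$ be the transfer operator of $f_a$ on $L^1(I)$. For each $\psi$, the function $\cL_a\psi$ depends continuously on $a$ in $L^1$. Indeed, this is clear for continuous $\psi$ vanishing near $\partial I$ and the critical points, and $\cL_a$ is a contraction.

Let $\psi$ range over a countable dense set of probability densities, $k$ over the positive integers, and $J$ over the non-degenerate intervals in $I$ with rational endpoints. Consider the conditions:
\begin{itemize}
\item $\|\cL_a^j\psi-\rho\|_{L^1}<1/k$ for some $j$;
\item $[0,1]\subset\operatorname{int}f_a^j(J)$ for some $j$;
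\item $\int_J\rho\,dx>0$, if $J\subset[0,1]$.
\end{itemize}
Each is open in $\mathcal X$ and holds for all $(a,\rho_a)$ with $a\in\cM$. So all of them hold on a residual set.

For a point of this set, $f_a$ is topologically exact and $\mu=\rho\,dx$ has support $\Lambda_a$. Since $\cL_a$ is a contraction fixing $\rho$, we have $\cL_a^j\psi\to\rho$ for every probability density $\psi$. Thus $\mu$ is exact in the measure-theoretic sense, and so has positive entropy \cite{Rok}. Ruelle's inequality \cite{Rue} gives $\int\log|Df_a|\,d\mu>0$.

Let $A$ be the set of points at which the conclusion of Birkhoff's theorem for $\mu$ fails, for some continuous function or for $\log|Df_a|$. Then $\mu(A)=0$, and $A$ is forward invariant up to a countable set. Writing $m'$ for normalized Lebesgue measure on $I$,
\[
 m'(A)\le m'(f_a^{-j}A)\to\mu(A)=0 .
\]
This proves part (a).

\subsection{Zero-noise limits.}
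Let $\cU$ range over a countable base of the weak topology on probability measures on $I$. Let $\mathcal A_\cU$ be the set of $(a,\rho)\in\mathcal X$ such that $f_a$ has a repelling cycle in $\Lambda_a$ whose invariant measure lies in $\cU$. It is open.

For an integer $L\ge2$, let $\mathcal B_{\cU,L}$ be the set of $(a,\rho)\in\mathcal X$ with the following property: for some $\sigma<1/L$, all $\sigma$-stationary measures for all $L$-noises lie in $\cU$. This set is open too. Indeed, the laws of $L$-noises form a weakly compact set, and for fixed $\sigma$ stationarity is a closed condition on the parameter, the law and the measure.

We claim that $\mathcal A_\cU$ lies in the closure of $\mathcal B_{\cU,L}$. Any point of $\mathcal A_\cU$ can be approximated by $(b,\rho_b)\in\mathcal A_\cU$ with $b\in\cM$. By Lemma~\ref{lemRetarget} we may assume that $\nu_b\in\cU$. Theorem~\ref{thmPert} then gives points $(a_n,\rho_{a_n})\in\mathcal B_{\cU,L}$ converging to $(b,\rho_b)$, which proves the claim.

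Hence each set $\mathcal A_\cU\setminus\mathcal B_{\cU,L}$ is nowhere dense. Choose $(a,\rho)$ outside all of them and in the residual set of the previous subsection. Since $f_a$ is topologically exact and has negative Schwarzian derivative, all its cycles in $\Lambda_a$ are repelling. It has the specification property on $\Lambda_a$ \cite{Blo}, so the measures on these cycles are dense among its invariant probability measures \cite{Sig}.

Let $\nu$ be an invariant probability measure, and choose basic neighbourhoods $\cU_j$ shrinking to $\nu$. Then $(a,\rho)\in\mathcal A_{\cU_j}$, and therefore $(a,\rho)\in\mathcal B_{\cU_j,j}$, for every $j\ge2$. This provides numbers $\sigma_j<1/j$. Any admissible noise is a $j$-noise for all large $j$, and its $\sigma_j$-stationary measures then lie in $\cU_j$. This proves part (b), and Theorem~\ref{thmMain}. \qed

\end{document}
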